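\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\medskip\noindent\textbf{Proof.} }
\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Short-Time Existence for\\ the Motion of a Fermi Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Landau's collisionless kinetic equation for a Fermi liquid at zero temperature is a nonlinear evolution equation for the Fermi surface. We show that it is locally well-posed in Sobolev spaces, in every dimension $d\ge2$, under a pointwise stability condition that permits undamped zero sound. The result applies near every positively curved equilibrium that satisfies Pomeranchuk's inequality, and we show that it can fail near nonconvex ones. It also applies to the Vlasov--Benney equation with arbitrary smooth convex water-bag data, for which it justifies the quasineutral limit.
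\end{abstract}

\section{Introduction}

This paper concerns the initial value problem for the motion of a Fermi surface in $d\ge 2$ space dimensions. The simplest instance is the Vlasov--Benney equation
\begin{equation}
f_t+p\cdot\nabla_xf-\nabla_x\rho\cdot\nabla_pf=0,\qquad \rho=\int f\,dp,
\label{vb}
\end{equation}
for a distribution $f(t,x,p)$ which, at each $(t,x)$, is the indicator function of a bounded set $\Omega(t,x)$ of momenta. We show that if the sets $\Omega(0,x)$ are convex, and their boundaries have finitely many derivatives in $(x,p)$, the number depending only on $d$, then \eqref{vb} has a unique solution of this form for a short time. Neither smallness nor analyticity is required.

Equation \eqref{vb} is a special case of Landau's collisionless equation for a Fermi liquid \cite{landau}, given in \eqref{landau} below. Indicator functions describe the liquid at zero temperature; $\Omega$ is the Fermi sea, and its boundary is the Fermi surface. The motion of this surface is the classical field theory that underlies nonlinear bosonization \cite{ddms}. In plasma physics the same solutions are called water bags, and \eqref{vb} is the formal quasineutral limit of the Vlasov--Poisson system for ions.

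The force in these equations has one derivative fewer than $f$. Since they contain no length scale, a growing mode at one wavelength produces arbitrarily fast growth at shorter ones. Short-time solutions can be constructed for analytic data \cite{jn}, but \eqref{vb} is ill-posed in Sobolev spaces near unstable profiles, whether smooth \cite{bn,hkn} or rough \cite{baradat}.

Apart from monokinetic solutions, which satisfy fluid equations, the positive results at finite regularity are of two kinds. In one dimension, Bardos and Besse \cite{bb} treat profiles with one bump by means of a water-bag decomposition; see \cite{grenier,bg} for related work on the quasineutral limit. A single bag in one dimension is an interval, and its endpoints satisfy the equations of gas dynamics. In any dimension, Han-Kwan and Rousset \cite{hkr} prove well-posedness, and justify the quasineutral limit, for data that are smooth in $p$ and whose Penrose dispersion function is bounded away from zero. The recent Cauchy theory of Baradat, Ertzbischoff and Han-Kwan \cite{beh} allows data that are rough in $p$, but requires a force that is one derivative smoother than the moments of $f$.

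A Fermi sea in $d\geq2$ is covered by none of these results. It has infinitely many degrees of freedom at each point, and $f$ is discontinuous. Moreover, for a ball in two or three dimensions the dispersion function is unbounded at the edge of the continuous spectrum and has a real zero beyond it, corresponding to Landau's zero sound. Thus both the Sobolev norms and the Penrose constant in \cite{hkr} degenerate if one smooths out the jump. To our knowledge, the existence of non-analytic solutions has remained open even for general small perturbations of a ball.

Our main result, Theorem~\ref{th:main}, gives existence, uniqueness and Lipschitz dependence on the data whenever each $\Omega(0,x)$ satisfies a stability condition. As in \cite{hkr}, the solution is obtained with one derivative fewer than the data. The theorem has two principal consequences. For \eqref{vb}, it applies to all smooth convex seas, and shows that the quasineutral limit holds with an error of the order of the square of the Debye length. For an arbitrary smooth dispersion law and Landau interaction, it applies near each positively curved equilibrium that satisfies Pomeranchuk's inequality \cite{pom}. The geometric hypothesis cannot be omitted. Theorem~\ref{th:ill} shows that well-posedness fails near planar Fermi curves with simple inflection points, for any repulsive contact interaction, although Pomeranchuk's inequality holds for them.

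The proof divides space-time frequencies according to their phase velocity, in the manner of Kreiss \cite{kreiss}. Near zero sound and near the edge of the continuous spectrum, we cancel the highest-order term in the energy estimate by using the symmetry that the Hamiltonian structure imposes on the interaction kernel. Hunter \cite{hunter} used such a cancellation for nonlocal scale-invariant waves in one dimension, where the conserved momentum is positive. Here the corresponding quadratic form is indefinite and singular, and we replace it by the bounded symmetrizer \eqref{defS}. At the remaining phase velocities we follow \cite{hkr} in treating the Penrose condition as an ellipticity condition. This requires a velocity averaging estimate (compare \cite{glps}) on the moving surface.

Section~\ref{sec:eq} contains the equation for the surface and the stability condition. We examine this condition for the examples above in Section~\ref{sec:ex}. The two theorems are proved in Section~\ref{sec:loc}, and the averaging estimate in Section~\ref{sec:av}.

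\section{The evolution equation}
\label{sec:eq}

Let $x\in\T^d=(\R/2\pi\mathbb Z)^d$ and $p\in\R^d$, with $d\ge2$. Landau's equation is
\begin{equation}
\begin{gathered}
f_t+\nabla_pE\cdot\nabla_xf-\nabla_xE\cdot\nabla_pf=0,\\
E(t,x,p)=E_0(p)+\int F(p,p')f(t,x,p')\,dp'.
\end{gathered}
\label{landau}
\end{equation}
The functions $E_0$ and $F$ are real and $C^\infty$, and
\begin{equation}
F(p,p')=F(p',p).
\label{sym}
\end{equation}
Equation \eqref{vb} is the case $E_0=|p|^2/2$, $F=1$. We take $f=1_{\Omega(t,x)}(p)$, and write $\Sigma=\partial\Omega$, with outward normal $n$ and surface measure $d\sigma$.

\subsection{Polar variables}

Fix a smooth map $q:\T^d\to\R^d$, and suppose that $\Sigma$ is a radial graph about $q$,
\[
p=q(x)+R(t,x,\theta)\theta,\qquad \theta\in\Sp,\quad R>0,
\]
where $\Sp$ is the unit sphere in $\R^d$. Any smooth family of convex seas has this form, with $q$ the centroid. As the unknown we use $w=R^d/d$, so that $\|f-\tilde f\|_{L^1}=\|w-\tilde w\|_{L^1}$. With $p,p'$ the points of $\Sigma$ in the directions $\theta,\theta'$, define
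\begin{equation}
V=\nabla_pE(p),\quad N=R^{d-1}\theta-R^{-1}\nabla_\theta w,\quad
\cF\eta(\theta)=\int_\Sp F(p,p')\eta(\theta')\,d\theta'.
\label{triple}
\end{equation}
Then $N\,d\theta=n\,d\sigma$.

The indicator function is a distributional solution of \eqref{landau} exactly when the Hamiltonian vector field is tangent to the zero set of
\[
\Phi(t,x,p)=w\bigl(t,x,(p-q)/|p-q|\bigr)-|p-q|^d/d.
\]
On that set $\nabla_p\Phi=-N$ and $\Phi_{x_i}=w_{x_i}+N\cdot q_{x_i}$. We therefore obtain the case $\eps=0$ of
\begin{equation}
w_t+V\cdot\nabla_xw+N\cdot U=0,\qquad U=Q+\cF K_\eps\nabla_xw,
\label{weq}
\end{equation}
where
\[
K_\eps=(1-\eps^2\Delta_x)^{-1},\qquad
Q_i=V\cdot\nabla_xq_i+\int_\Omega q_{x_i}\cdot\nabla_{p'}F(p,p')\,dp'.
\]
Note that $V$, $Q$ and $\cF$ involve no derivatives of $w$.

In general we use $\eps>0$ only as a regularization. If $E_0=|p|^2/2$ and $F=1$, however, then \eqref{weq} is equivalent to the Vlasov--Poisson system for ions with Debye length $\eps$,
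\begin{equation}
f_t+p\cdot\nabla_xf-\nabla_x\Psi\cdot\nabla_pf=0,\qquad \Psi-\eps^2\Delta_x\Psi=\rho-1.
\label{vp}
\end{equation}

\subsection{Hamiltonian structure}

Condition \eqref{sym} says that $E$ is the variational derivative of the Hamiltonian
\[
\iint E_0f\,dp\,dx+\frac12\iiint F(p,p')f(x,p)f(x,p')\,dp\,dp'\,dx.
\]
It makes $\cF$ self-adjoint on $L^2(\Sp)$.

Any sea that is independent of $x$ is a steady solution. A plane-wave perturbation $\eta(\theta)e^{i|\xi|(e\cdot x-ct)}$ of $w$, with $e=\xi/|\xi|$, satisfies the linearized equation if $P\eta=0$, where
\begin{equation}
P=a+\kappa b\cF,\qquad a=V\cdot e-c,\qquad b=N\cdot e,
\label{defP}
\end{equation}
and $\kappa=(1+\eps^2|\xi|^2)^{-1}$. Functions of $\theta$ are identified with multiplication operators. The substitution $\eta=b\phi$ leads to Landau's equation for zero sound,
\begin{equation}
a\phi+\kappa\cF(b\phi)=0.
\label{mode}
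\end{equation}
The quadratic invariant associated with translations is $\int b|\phi|^2d\theta$, and its sign on a mode is the Krein signature.

For real $c$, the operator $b^{-1}P$ is formally self-adjoint, but $b$ changes sign. If $a$ and $b$ have no common zero, we can remove the singularity by setting
\begin{equation}
S=\beta-\kappa\cF\alpha,\qquad \alpha=\frac{a}{a^2+b^2},\qquad \beta=\frac{b}{a^2+b^2}.
\label{defS}
\end{equation}
Indeed, $\alpha a+\beta b=1$, and hence
\begin{equation}
SP=\beta a+\kappa\left(\cF-\alpha a\cF-\cF\alpha a\right)-\kappa^2\cF\alpha b\cF=(SP)^*.
\label{SP}
\end{equation}

\subsection{The stability condition}

Fix $e\in\Sp$ and $\kappa\in[0,1]$. We call a real number $c$ \emph{definite} if, for one choice of sign,
\[
\pm b>0\ \text{ on }\{a=0\},\qquad\text{and}\qquad \pm\int b|\phi|^2\,d\theta>0
\]
for each nonzero solution $\phi\in L^2(\Sp)$ of \eqref{mode}. We call $c$ \emph{regular} if $\nabla_\theta a\ne0$ on $\{a=0\}$ and the equation
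\begin{equation}
\psi+\kappa\cF\bigl[(a-i0)^{-1}b\psi\bigr]=0
\label{pen}
\end{equation}
has no nonzero solution $\psi\in C^2(\Sp)$.

A triple $(V,N,\cF)$, or the sea that defines it by \eqref{triple}, is \emph{stable} if, for all $e\in\Sp$ and $\kappa\in[0,1]$,
\begin{enumerate}
\item[(i)] equation \eqref{mode} has no nonzero $L^2$-solution with $\Im c>0$;
\item[(ii)] every real $c$ is definite or regular.
\end{enumerate}
The condition on \eqref{pen} is that of Penrose \cite{penrose}. At a definite speed, undamped modes and critical points of $a$ are both allowed.

\section{Examples}
\label{sec:ex}

We verify the stability condition in two cases, and then give a case in which it fails. In the first of them, `smooth' may be read as $C^{k+1}$, with $k$ as in Section~\ref{sec:not}.

\subsection{The Vlasov--Benney equation}

\begin{proposition}
\label{p:vb}
If $E_0=|p|^2/2$ and $F=1$, then every bounded convex sea with smooth boundary is stable.
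\end{proposition}

\pf Let $[u_-,u_+]$ be the range of $u=p\cdot e$ on $\Sigma$, and let $A(u)$ be the $(d-1)$-dimensional volume of the section $\Omega\cap\{p\cdot e=u\}$. By the divergence theorem, the image $\nu$ of the measure $(n\cdot e)\,d\sigma$ under $p\mapsto u$ is $-A'$.

At a critical point of $u$ on $\Sigma$ we have $n=\pm e$, so $u=u_\pm$ by convexity. Hence $\nu$ has a smooth density on $(u_-,u_+)$, which is negative near $u_-$ and positive near $u_+$. Brunn's theorem states that $A^{1/(d-1)}$ is concave on $[u_-,u_+]$. It follows that if $u_0\in(u_-,u_+)$ is any zero of the density, then $A$ is maximal at $u_0$ and
\begin{equation}
(u-u_0)\,d\nu\ge0.
\label{bump}
\end{equation}

We now adapt the classical argument for profiles with one bump. If $u_-<c<u_+$, a solution of \eqref{pen} is constant, and can be nonzero only if
\[
1+\kappa\int\frac{d\nu}{u-c-i0}=0.
\]
The imaginary part of this equation forces the density to vanish at $c$. The real part is then at least $1$, by \eqref{bump} with $u_0=c$. So $c$ is regular.

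Suppose next that $\Im c>0$, or that $c\in\R\setminus(u_-,u_+)$, and let $\phi\neq0$ solve \eqref{mode}. Then $a\phi$ is constant. If the constant is zero, then $c=u_\pm$ and $\phi$ is supported where $n=\pm e$. Otherwise $\kappa>0$, the function $\phi$ is a multiple of $1/a\in L^2$, and $\int d\nu/(u-c)=-1/\kappa$. Therefore
\[
(\bar c-u_0)\int\frac{d\nu}{|u-c|^2}=\frac1\kappa+\int\frac{(u-u_0)\,d\nu}{|u-c|^2}>0.
\]
In both cases $c$ is real and $\int b|\phi|^2d\theta$ has the sign of $c-u_0$. The function $b$ has the same sign on $\{a=0\}$. This proves (i), and shows that all real $c\notin(u_-,u_+)$ are definite. $\Box$

\subsection{Fermi liquids near equilibrium}

A sea is an \emph{equilibrium} if $V=|V|n\neq0$ on $\Sigma$, so that $\Sigma$ is a level surface of $E$. Let
\[
\mathcal Q_\kappa(\psi)=\int_\Sigma|V||\psi|^2d\sigma+\kappa\iint_{\Sigma\times\Sigma}F(p,p')\psi(p')\overline{\psi(p)}\,d\sigma'd\sigma.
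\]
Pomeranchuk's inequality is the condition
\begin{equation}
\mathcal Q_1(\psi)>0\qquad\text{for all nonzero }\psi\in L^2(\Sigma).
\label{pom}
\end{equation}
For an isotropic liquid in three dimensions, it is the familiar requirement $1+F_l/(2l+1)>0$ on the Landau parameters.

\begin{proposition}
\label{p:pom}
An equilibrium that has positive principal curvatures and satisfies \eqref{pom} is stable.
\end{proposition}

\pf The form $\mathcal Q_\kappa$ is a convex combination of $\mathcal Q_0$ and $\mathcal Q_1$, so it is positive. Where $n\cdot e=0$, the vector $e$ is tangent to $\Sigma$, and the derivative of $n\cdot e$ along $e$ is a normal curvature. Thus $0$ is a regular value of $n\cdot e$ and of $V\cdot e$.

If $\phi\ne0$ solves \eqref{mode}, multiplication by $b\bar\phi$ and integration give
\[
c\int b|\phi|^2d\theta=\mathcal Q_\kappa\bigl((n\cdot e)\phi\bigr)>0.
\]
This proves (i). Since $n\cdot e=c/|V|$ on $\{a=0\}$, it also shows that every real $c\neq0$ is definite. For $c=0$ we have $(a-i0)^{-1}b\,d\theta=d\sigma/|V|$, and \eqref{pen} implies $\mathcal Q_\kappa(\psi/|V|)=0$. So $c=0$ is regular. $\Box$

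\subsection{Nonconvex Fermi curves}

Let $d=2$ and let $F=g$ be a positive constant. Then $V=\nabla E_0$, and every equilibrium satisfies \eqref{pom}. For any sea, a zero of
\[
D(c)=1+g\int_\Sigma\frac{n\cdot e}{V\cdot e-c}\,d\sigma
\]
with $\Im c>0$ gives a growing mode $\eta=b/a$ for $\kappa=1$. The next result is in the spirit of the structural instabilities of Hagstrom and Morrison \cite{hm}, but here the perturbation is small in $C^\infty$.

\begin{proposition}
\label{p:non}
Let $\Sigma$ be a $C^\infty$ equilibrium curve whose curvature vanishes somewhere and has only simple zeros. Then there are curves arbitrarily close to $\Sigma$ in $C^\infty$ for which $D$ has a zero in $\Im c>0$, with $e$ parallel to a vector in $\mathbb Z^2$.
\end{proposition}

\pf Let $e$ be tangent to $\Sigma$ at an inflection point $p_0$. Then $n\cdot e$ has a double zero at $p_0$, and we choose the sign of $e$ so that this zero is a local minimum. All zeros of $n\cdot e$ are simple or double. Since $n\cdot e$ changes sign, it has a simple zero $p_1$.

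First tilt the curve slightly near $p_1$, keeping $p_1$ on it, so that $n\cdot e>0$ at $p_1$. The point $p_1$ is still a simple zero of $V\cdot e$, and the only zero on the deformed arc. Let $c\to0$ nontangentially in the upper half-plane. Away from this arc the integrand in $D$ is bounded and tends to $1/|V|$ almost everywhere. On the arc we use Plemelj's formula. We find that $D(c)\to D_*$, where $D_*$ is close to $1+g\int d\sigma/|V|$ and $\Im D_*>0$. Thus $D_*$ lies in the open first quadrant.

Now take coordinates $(s,y)$ centered at $p_0$, with axes $e$ and $n(p_0)$. The curve is locally a graph $y=h(s)=O(s^3)$, and $(n\cdot e)\,d\sigma=-h'\,ds$. Replace $h$ by $h+\mu s\vartheta(s)$, where $\mu>0$ and $\vartheta$ is a cutoff with small support that equals $1$ near $0$. On the new arc,
\[
V\cdot e=a_2s^2+a_1\mu s+O(|s|^3+\mu s^2),\qquad a_2>0,
\]
and $|V\cdot e-\mu^2z|\ge C^{-1}(s^2+\mu^2)$, locally uniformly in $\Im z>0$. Let $D_\mu$ be the dispersion function of the new curve. We apply dominated convergence directly to the term containing $h'$, and after the change of variable $s\mapsto\mu s$ to the term containing $\mu(s\vartheta)'$. This gives
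\[
\lim_{\mu\to0}D_\mu(\mu^2z)=D_*-g\int_\R\frac{ds}{a_2s^2+a_1s-z}
=D_*-\frac{\pi g}{\sqrt{-a_2z-a_1^2/4}},
\]
locally uniformly. The last fraction maps the upper half-plane onto the open first quadrant, so the limit has a zero. By Hurwitz's theorem so does $D_\mu$ for small $\mu$, and the zero persists when $e$ is moved to a nearby rational direction. $\Box$

\section{Existence of smooth solutions}
\label{sec:loc}

The derivatives of a solution of \eqref{weq} satisfy equations with principal part
\begin{equation}
L=\partial_t+V\cdot\nabla_x+W\cdot\nabla_\theta+B,\qquad B=N\cdot\cF K_\eps\nabla_x,
\label{defL}
\end{equation}
where $W$ is the component of $-U/R$ tangent to $\Sp$. We first study \eqref{defL} for arbitrary real coefficients, with $\cF$ an integral operator in $\theta$ whose kernel is real and symmetric for each $(t,x)$. Norms of $\cF$ in $C^k$ refer to this kernel.

\subsection{Notation}
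\label{sec:not}

We write $z=(t,x)$, $\zeta=(\tau,\xi)$ and $\Lambda=(1-\Delta_z)^{1/2}$. The $L^2$-norm in all the variables of a function is $\|\cdot\|$. We put $H^m=H^m(\T^d\times\Sp)$, and denote the norm of $L^2_tH^1$ by $\|\cdot\|_1$. The letter $Z$ stands for one of the $\partial_{x_i}$ or a rotation field on $\Sp$. Constants are always independent of $\eps$.

We use two standard facts about operators $\Op(\sigma)=\sigma(z,D_z)$ whose symbols are bounded maps between Hilbert spaces; see \cite{cv} and \cite[\S18.1]{hor}. First, there is an $n_0=n_0(d)$ such that the norm of $\Op(\sigma)$ on $L^2$ is at most $C\|\sigma\|_{C^{n_0}}$. Second, if $\sigma$, $\sigma'$ are symbols of type $(1,0)$ and orders $s$, $s'$, then
\begin{equation}
\Op(\sigma)\Op(\sigma')-\Op(\sigma\sigma')\qquad\text{and}\qquad \Op(\sigma')^*-\Op(\sigma'^*)
\label{calc}
\end{equation}
have orders $s+s'-1$ and $s'-1$, with bounds that involve finitely many seminorms. Both vanish if $\sigma'$ is independent of $z$. They are therefore $O(\delta)$ if $\sigma'$ is within $O(\delta)$ of such a symbol.

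Fix an integer $j$ with $H^j(\Sp)\subset C^{2n_0+6}(\Sp)$, and define the dual pair
\[
\cY=H^{1/2}\bigl(\R^{1+d};H^{-j}(\Sp)\bigr),\qquad \cY'=H^{-1/2}\bigl(\R^{1+d};H^{j}(\Sp)\bigr).
\]
The linear estimates use only a bounded number of derivatives of the coefficients. We fix an integer $k=k(d)\ge2j+10$ that exceeds this number. By mollification in $z$, the bounds for \eqref{calc} apply to coefficients of class $C^k$.

\subsection{The linearized operator}

We begin by expressing stability in terms of the operator $P$ in \eqref{defP}.

\begin{proposition}
\label{p:sym}
Let $(V,N,\cF)$ be a stable triple of class $C^k$, and let $e\in\Sp$, $\kappa\in[0,1]$.

\smallskip\noindent
(a) If $\Im c>0$, then $P$ is invertible on $L^2(\Sp)$.

\smallskip\noindent
(b) If $c$ is regular, then $I+\kappa(a-i0)^{-1}b\cF$ is invertible on $H^{-j}(\Sp)$.

\smallskip\noindent
(c) If $c$ is definite, then there is a $C>0$ such that
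\begin{equation}
\pm\Re\langle Sv,v\rangle+C\|Pv\|^2\ge C^{-1}\|v\|^2\qquad\text{for all }v\in L^2(\Sp).
\label{coer}
\end{equation}
\end{proposition}

\pf The operators in (a) and (b) are compact perturbations of invertible ones, so it suffices to prove injectivity. If $v$ is in the kernel in (a), then $\phi=-\kappa a^{-1}\cF v$ solves \eqref{mode} and $v=b\phi$. If $v$ is in the kernel in (b), then $\cF v$ solves \eqref{pen}. In each case it follows that $v=0$.

For (c), we take the upper sign. If $Pv=0$, then $\phi=S^*v=\beta v-\kappa\alpha\cF v$ satisfies $b\phi=v$ and $a\phi=-\kappa\cF v$. So $\phi$ solves \eqref{mode}, and
\[
\langle Sv,v\rangle=\int b|\phi|^2d\theta>0\qquad\text{unless }v=0.
\]
If \eqref{coer} were false, there would be unit vectors $v_i\rightharpoonup v$ with $Pv_i\to0$ and $\limsup\Re\langle Sv_i,v_i\rangle\le0$. Then $Pv=0$. Since $\cF$ is compact, $y_i=v_i-v$ satisfies $ay_i\to0$ and $\cF\alpha y_i\to0$. Since $\beta>0$ on $\{a=0\}$, we have $\beta+C_1a^2\ge1/C_1$ for some $C_1$. Hence
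\[
\langle Sv,v\rangle+C_1^{-1}\limsup\|y_i\|^2\le0.
\]
This gives $v=0$ and $y_i\to0$, contradicting $\|v_i\|=1$. $\Box$

\bigskip
The central estimate concerns coefficients that are nearly independent of $z$.

\begin{proposition}
\label{p:loc}
Let $(V_0,N_0,\cF_0)$ be a stable triple of class $C^k$. There are $\delta,C>0$ with the following property. If the coefficients $(V,N,\cF,W)$ are defined for $z\in\R^{1+d}$ and lie within $\delta$ of $(V_0,N_0,\cF_0,0)$ in $C^k$, then
\begin{equation}
\|u\|\le C\cE(u),\qquad \cE(u)=\|(L+1)u\|+\|W\|_{C^k}\|\Lambda^{-1}\nabla_\theta u\|,
\label{locest}
\end{equation}
for all $\eps\ge0$ and $u\in H^1(\R^{1+d}\times\Sp)$.
\end{proposition}

\pf A superscript $0$ marks operators formed with $(V_0,N_0,\cF_0,0)$. Multiplication by a $C^1$ function is bounded on $H^{-1}_z$, so
\begin{equation}
\|\Lambda^{-1}(L^0+1)u\|\le C\cE(u)+C\delta\|u\|.
\label{rough}
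\end{equation}
If $\chi$ is a scalar Fourier multiplier of order zero in $z$, then it commutes with $L^0$ and $K_\eps$, and its commutators with the coefficients have order $-1$. Hence
\begin{equation}
\|[B,\chi]u\|\le C\delta\|u\|,\qquad \cE(\chi u)\le C\cE(u)+C\delta\|u\|.
\label{comm}
\end{equation}

For $\xi\ne0$, let
\[
\omega(\zeta)=(e,c,\kappa)=\left(\frac{\xi}{|\xi|},-\frac{\tau}{|\xi|},\frac1{1+\eps^2|\xi|^2}\right).
\]
Then $L=W\cdot\nabla_\theta+i\Op(|\xi|P)$. Given $\omega_0\in\Sp\times\R\times[0,1]$ and a small $r>0$, put
\begin{equation}
\Gamma_r=\{\zeta:\ |\xi|>1/r,\ |\omega(\zeta)-\omega_0|<r\}.
\label{cone}
\end{equation}
On $\Gamma_{2r}$, the quantity $|\xi|$ is comparable to $1+|\zeta|$, and $\omega$ is a symbol of order zero uniformly in $\eps$. Let $\chi$ be a real multiplier, uniformly of order zero, that equals $1$ on $\Gamma_r$ and is supported in $\Gamma_{2r}$. We first prove \eqref{locest} when $\hat u$ is supported in $\Gamma_r$, choosing $r$ and then $\delta$ small, depending on $\omega_0$.

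\step{Definite speeds} On $\Gamma_{2r}$ the function $a^2+b^2$ is bounded below, so \eqref{defS} defines an operator $\mathbf S=\Op(\chi S)$ of order zero. By \eqref{SP} and \eqref{calc}, the operator $\mathbf S\Op(\chi|\xi|P)$ differs from its adjoint by $O(\delta)$ on $L^2$. Since $u=\chi u$,
\[
|\Re\langle i\mathbf S\Op(|\xi|P)u,u\rangle|\le C\delta\|u\|^2.
\]
Next consider $\Re\langle\mathbf SW\cdot\nabla_\theta u,u\rangle$. The part containing $\cF\alpha$ is $O(\delta)\|u\|^2$, after an integration by parts against the kernel of $\cF$. For the other part, put $\mathbf b=\Op(\chi\beta)$. Then
\[
\mathbf bW\cdot\nabla_\theta+(\mathbf bW\cdot\nabla_\theta)^*
=(\mathbf bW-W\mathbf b^*)\cdot\nabla_\theta-W\cdot[\nabla_\theta,\mathbf b^*]-(\dv_\theta W)\mathbf b^*,
\]
and $\mathbf bW-W\mathbf b^*$ has order $-1$, with norm $O(\|W\|_{C^k})$. Taking the real part of $\langle\mathbf S(L+1)u,u\rangle$ and using $\mathbf S-\mathbf S^0=O(\delta)$, we get
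\[
|\Re\langle\mathbf S^0u,u\rangle|\le C_r\bigl(\cE(u)+\delta\|u\|\bigr)\|u\|.
\]
From \eqref{rough} and $|\xi|>1/r$, we also have
\[
\|\Op(P^0)u\|\le r\|u\|+C\cE(u)+C\delta\|u\|.
\]
Inequality \eqref{coer} holds with a fixed constant for $\omega$ near $\omega_0$. Apply it to $\hat u(\zeta)$, integrate in $\zeta$, and insert the last two bounds. For $r$ and then $\delta$ small, this gives \eqref{locest}.

\step{Regular speeds} Define the skew-adjoint transport operator and its resolvent,
\begin{equation}
X=\partial_t+V\cdot\nabla_x+W\cdot\nabla_\theta+\tfrac12(\dv_xV+\dv_\theta W),\qquad G=(1+X)^{-1}.
\label{defX}
\end{equation}
By \eqref{comm}, we have $(1+X)u+\chi Bu=h$ with $\|h\|\le\cE(u)+C\delta\|u\|$. Thus
\begin{equation}
u=Gh-G\chi Bu.
\label{duh}
\end{equation}
The operator $B$ is bounded from $\cY$ to $\cY'$, and $B-B^0=O(\delta)$ between these spaces. By Proposition~\ref{p:av} in Section~\ref{sec:av}, the operators $G\chi:\cY'\to L^2$ and $\chi G:L^2\to\cY$ are bounded, and $\chi G\chi B-\chi G^0\chi B^0$ tends to zero on $\cY$ as $\delta\to0$. Applying $\chi$ to \eqref{duh}, we find
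\[
\|(I+G^0B^0)u\|_\cY\le C\|h\|+o(1)\|u\|_\cY.
\]
The symbol of $I+G^0B^0$ is $I+\kappa(a-i/|\xi|)^{-1}b\cF_0$. By Propositions~\ref{p:sym}(b) and \ref{p:av}(a), it is uniformly invertible on $H^{-j}(\Sp)$ for $\zeta\in\Gamma_r$ if $r$ is small. Hence $\|u\|_\cY\le C\|h\|$ for small $\delta$. Then \eqref{duh} gives $\|u\|\le C\|h\|$, and \eqref{locest} follows.

\step{The remaining frequencies} Choose $c_1\geq 1$ so that $\|(P^0)^{-1}\|\le2/|c|$ for all complex $c$ with $|c|\ge c_1$. Cover the compact set $\Sp\times[-c_1,c_1]\times[0,1]$ by finitely many of the balls $|\omega-\omega_0|<r$ found above. Compose a subordinate partition of unity with $\omega(\zeta)$, and cut it off to large $|\xi|$. We obtain multipliers $\chi_1,\chi_2,\dots$ of order zero, each supported in one of the sets $\Gamma_r$, such that $\chi_0=1-\sum_{i\geq1}\chi_i$ is supported in
\[
\{|\tau|\ge c_1|\xi|\}\cup\{|\zeta|\le C\}.
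\]
The symbol of $L^0+1$ is $i|\xi|P^0$ evaluated at $c=(i-\tau)/|\xi|$, or $1+i\tau$ if $\xi=0$. Its inverse is $O((1+|\zeta|)^{-1})$ on the first set by the choice of $c_1$. The same holds on the second set by Proposition~\ref{p:sym}(a) and compactness in $(\zeta,\kappa)$. So \eqref{rough} implies \eqref{locest} for $\chi_0u$. Finally, \eqref{comm} gives
\[
\|u\|\le C\sum_{i\geq0}\cE(\chi_iu)\le C\cE(u)+C\delta\|u\|,
\]
and we decrease $\delta$ once more. $\Box$

\bigskip
Scale invariance now allows us to treat coefficients of any size.

\begin{proposition}
\label{p:lin}
Let $(V_*,N_*,\cF_*)$ be of class $C^k$ in $x\in\T^d$ and the angular variables, and stable for each $x$. There is a $\delta_*>0$, and for each $M$ there are $T_0\in(0,1]$ and $C$, with the following property. Suppose that $0<T\le T_0$, that the coefficients of $L$ on $0\le t\le T$ are bounded by $M$ in $C^{2k+2}$, and that $(V,N,\cF)|_{t=0}$ is within $\delta_*$ of $(V_*,N_*,\cF_*)$ in $C^k$. Then, on $[0,T]$,
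\begin{equation}
\|e^{-\gamma t}\eta\|_1\le C\gamma^{-1/2}\|\eta(0)\|_{H^2}+C\gamma^{-1}\|e^{-\gamma t}L\eta\|_1
\label{linest}
\end{equation}
for all $\gamma\ge1/T$, $\eps\in[0,1]$ and $\eta\in C([0,T];H^2)\cap C^1([0,T];H^1)$.
\end{proposition}

\pf It is enough to consider $\eps>0$, since we can let $\eps\to0$ in \eqref{linest}. Extend the coefficients to $|t|\le2$ by their Taylor polynomials of degree $k+1$ at $t=0$ and $t=T$. The extensions are bounded by $CM$ in $C^{k+1}$, and the kernel remains symmetric. We claim that there are $t_0,\gamma_0>0$ such that
\begin{equation}
\gamma\|u\|_1\le C\|(L+\gamma)u\|_1
\label{res}
\end{equation}
for $\gamma\ge\gamma_0$ and all $u\in L^2_tH^2\cap H^1_tH^1$ supported in $|t|\le t_0$.

For $x_0\in\T^d$, let $\delta(x_0)$ be the constant of Proposition~\ref{p:loc} for the starred triple at $x_0$. Choose a ball about $x_0$ on which that triple varies by at most $\delta(x_0)/4$ in the angular $C^k$-norm. Cover $\T^d$ by finitely many of the concentric balls of half the radius, and let $\delta_*$ be the least of the corresponding numbers $\delta(x_0)/4$. Choose $t_0$ so that the coefficients differ from their initial values by at most $\delta_*$ in $C^k$ for $|t|\le2t_0$.

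For each of these balls, use a cutoff in $z$ to interpolate between $(V,N,\cF,W)$ and $(V_*,N_*,\cF_*,0)|_{x_0}$. This produces an operator $\tilde L$ on $\R^{1+d}\times\Sp$ whose coefficients agree with those of $L$ on the smaller ball for $|t|\le t_0$. In the variable $\gamma z$, the operator $\gamma^{-1}\tilde L$ has the form \eqref{defL}, with $W/\gamma$ and $\gamma\eps$ in place of $W$ and $\eps$. Every derivative of its coefficients that involves $z$ is $O(1/\gamma)$. So Proposition~\ref{p:loc} applies for large $\gamma$, and in the original variables it reads
\begin{equation}
\|v\|\le C\gamma^{-1}\|(\tilde L+\gamma)v\|+C\|(\gamma^2-\Delta_z)^{-1/2}\nabla_\theta v\|.
\label{scaled}
\end{equation}

Take $v=\vartheta(x)u_{x_i}$, where $\vartheta$ belongs to a partition of unity subordinate to the smaller balls and $u$ is extended periodically. The kernel of $K_\eps\nabla_x$, multiplied by $|x|$, is bounded in $L^1(\R^d)$ uniformly in $\eps$. Also $|\vartheta(x)-\vartheta(y)|\le C|x-y|$, and this difference vanishes unless $x$ or $y$ lies in the ball. Hence $[\tilde L,\vartheta]$ is bounded from periodic $L^2$-functions to $L^2(\R^{1+d}\times\Sp)$. Moreover, $\vartheta\tilde Lu_{x_i}=\vartheta Lu_{x_i}$ and $\|[L,\partial_{x_i}]u\|\le C\|u\|_1$. Summing \eqref{scaled}, we obtain
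\[
\|\nabla_xu\|\le C\gamma^{-1}\bigl(\|(L+\gamma)u\|_1+\|u\|_1\bigr)+C\|\nabla_\theta u\|.
\]
On the other hand, $Bu$ and its angular derivatives are bounded by $C\|\nabla_xu\|$. The energy estimate for the transport operator $L-B+\gamma$, applied to $u$ and its derivatives along the rotation fields, therefore gives
\[
\|u\|+\|\nabla_\theta u\|\le C\gamma^{-1}\bigl(\|(L+\gamma)u\|_1+\|u\|_1\bigr).
\]
These two inequalities imply \eqref{res}.

To deduce \eqref{linest}, we may subtract $\eta(0)$ from $\eta$ and assume that $\eta(0)=0$. Extend $\eta$ by zero to $t<0$, and to $[T,2T]$ by solving $L\eta=0$. This is possible because $B$ is bounded on $H^2$ when $\eps>0$. For a large constant $A$ and $t<2T$, put
\[
u=e^{-\gamma t}(2T-t)^A\eta,\qquad \tilde\gamma(t)=\gamma+\frac{A}{2T-t},
\]
so that $(L+\tilde\gamma)u=e^{-\gamma t}(2T-t)^AL\eta$. Choose $\varphi\in C_c^\infty(\R)$ with $\sum_{i\in\mathbb Z}\varphi(s-i)^2=1$, and let $\varphi_i(t)=\varphi(\sqrt A\log(2T-t)-i)$. Then $|\varphi_i'|\le CA^{-1/2}\tilde\gamma$, and the relative variation of $\tilde\gamma$ on the support of $\varphi_i$ is $O(A^{-1/2})$.

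If $T_0\le\min(t_0/2,1/\gamma_0)$, we can apply \eqref{res} to each $\varphi_iu$, using a value of $\tilde\gamma$ on the support of $\varphi_i$. Squaring and summing, we get
\[
\|\tilde\gamma u\|_1\le C\|(L+\tilde\gamma)u\|_1+CA^{-1/2}\|\tilde\gamma u\|_1.
\]
Fix $A$ so that the last term is absorbed. Since $L\eta=0$ for $t>T$, and $(2T-t)^A$ varies by a factor $2^A$ on $[0,T]$, this proves \eqref{linest}. $\Box$

\subsection{Local existence}

Let $l=2k+3$ and $m_0=l+d+1$, so that $H^{m_0-1}\subset C^l$. The integer $m_0$ depends only on $d$, and we have not tried to minimize it.

\begin{theorem}
\label{th:main}
Let $m\ge m_0$ be an integer, and let $w_*\in H^{m+1}$ be positive. Suppose that the sea defined by $w_*(x,\cdot)$ is stable for each $x\in\T^d$. Then there are $T,C>0$ and a neighborhood $\mathcal U$ of $w_*$ in $H^{m+1}$ such that, for all $w_0\in\mathcal U$ and $\eps\in[0,1]$, equation \eqref{weq} has a positive solution with $w(0)=w_0$ and
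\begin{equation}
\|w\|_{L^2(0,T;H^m)}+\|w_t\|_{L^2(0,T;H^{m-1})}\le C.
\label{bound}
\end{equation}
This solution is unique among positive $C^2$-solutions, and it is $C^\infty$ if $w_0$ is. If $\tilde w$ is the solution for $\tilde w_0\in\mathcal U$ and $\tilde\eps\in[0,1]$, then
\begin{equation}
\sup_{0\le t\le T}\|w(t)-\tilde w(t)\|\le C\left(\|w_0-\tilde w_0\|_{H^2}+|\eps^2-\tilde\eps^2|\right).
\label{lip}
\end{equation}
\end{theorem}

\pf Let $\mu=\frac13\min w_*$. Take for $\mathcal U$ a ball so small that $w_0\ge2\mu$ and the triples of $w_0$ and $w_*$ are within $\delta_*$ of each other.

For $\eps>0$, the coefficients $V$ and $U$ are as regular as $w$, and \eqref{weq} is a quasilinear transport equation on $\T^d\times\Sp$. The usual energy method (see \cite[\S16.1]{taylor}) gives a local solution in $C_tH^{m+1}\cap C^1_tH^m$. It continues, with any additional regularity of the data, as long as $w$ is bounded in $C^1$ and bounded away from zero.

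\step{Uniform bounds} Suppose that
\begin{equation}
\|w(t)-w_0\|_{C^l}\le\mu\qquad\text{for }0\le t\le T'.
\label{boot}
\end{equation}
The operator $K_\eps$ is convolution with a probability measure. So \eqref{weq} bounds all space-time derivatives of $w$ up to order $l$, and the coefficients of $L$ satisfy the hypotheses of Proposition~\ref{p:lin} with a fixed $M$.

Equation \eqref{weq} expresses $w_t$ as the integral over $\theta'$ of a smooth function of
\[
x,\ \theta,\ \theta',\ w(\theta),\ w(\theta'),\ \nabla_xw(\theta),\ \nabla_\theta w(\theta),\ K_\eps\nabla_xw(\theta').
\]
Apply a product $Z^I$ of $|I|\le m-1$ vector fields. The terms containing $|I|+1$ derivatives of $w$ are those of $LZ^Iw$, except that $BZ^Iw$ is absent if $Z^I$ includes a rotation. In that case an integration by parts in $\theta'$ shows that $\|BZ^Iw\|_{H^1}\le C\|w\|_{H^m}$. The remaining terms are controlled by the Moser inequalities on $\T^d\times\Sp\times\Sp$. Thus
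\begin{equation}
\|LZ^Iw\|_{H^1}+\|w_t\|_{H^{m-1}}\le C\left(1+\|w\|_{H^m}\right).
\label{tame}
\end{equation}
For $T'\le T_0$, estimate \eqref{linest} with $\gamma=1/T'$ now gives
\[
\|w\|_{L^2(0,T';H^m)}\le C\sqrt{T'}+CT'\|w\|_{L^2(0,T';H^m)}.
\]
If $T'$ is small, the left-hand side is at most $C\sqrt{T'}$, and \eqref{tame} implies $\|w(t)-w_0\|_{H^{m-1}}\le CT'$. Hence there is a $T>0$, independent of $\eps$ and $w_0$, such that \eqref{boot} with $T'\le T$ implies the same bound with $\mu/2$. By continuity, the solution exists on $[0,T]$ and satisfies \eqref{boot} and \eqref{bound} there.

If $w_0\in C^\infty$, then \eqref{tame} holds for every $m$, with a constant depending on $m$. Taking $\gamma$ large in \eqref{linest}, we obtain uniform bounds for all derivatives on the same interval.

\step{Differences} Let $w$ be a solution satisfying \eqref{boot} on $[0,T]$, and let $\tilde w$ be a positive $C^2$-solution with the same $\eps$. Then $\eta=w-\tilde w$ satisfies
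\begin{multline*}
\eta_t+V\cdot\nabla_x\eta+(N-\tilde N)\cdot U+N\cdot(U-\tilde U)\\
=(N-\tilde N)\cdot(U-\tilde U)-(V-\tilde V)\cdot\nabla_x\tilde w.
\end{multline*}
The quantities $V-\tilde V$, $N-\tilde N+R^{-1}\nabla_\theta\eta$ and $U-\tilde U-\cF K_\eps\nabla_x\eta$ are $O(\|\eta\|_{H^1})$ in $H^1$. So is the first product on the right, because both factors are bounded in $C^1$ and are $O(\|\eta\|_{H^1})$ in $L^2$. Therefore
\[
\|L\eta\|_{H^1}\le C\|\eta\|_{H^1}.
\]
If instead $\tilde w$ has parameter $\tilde\eps$ and is bounded in $C^l$, there is an additional term $O(|\eps^2-\tilde\eps^2|)$, since $K_\eps-K_{\tilde\eps}=(\eps^2-\tilde\eps^2)\Delta_xK_\eps K_{\tilde\eps}$.

With $\gamma$ large, \eqref{linest} bounds $\|\eta\|_1$ by the right-hand side of \eqref{lip}. The equation gives the same bound for $\|\eta_t\|$, and \eqref{lip} follows by integration in time. This also proves uniqueness.

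\step{The limit $\eps\to0$} By \eqref{lip}, the solutions converge in $C([0,T];L^2)$. By \eqref{bound} and the trace theorem they are bounded in $C([0,T];H^{m-1/2})$, so they converge in $C([0,T];H^{m-1})$. The limit solves \eqref{weq} with $\eps=0$, and inherits \eqref{bound}, \eqref{boot} and the higher bounds. The argument for differences therefore applies to it as well. $\Box$

\bigskip
Combining the theorem with Propositions~\ref{p:vb} and \ref{p:pom}, we obtain the results described in the introduction.

\begin{corollary}
Let $m\ge m_0$, and let $w_0\in H^{m+1}$ be positive and define convex seas $\Omega_0(x)$. Then \eqref{vb} has a solution $f=1_{\Omega(t,x)}$ with these data on some interval $[0,T]$, with the regularity and uniqueness stated in Theorem~\ref{th:main}. For $0<\eps\le1$, system \eqref{vp} has a solution $f^\eps$ of the same form, with the same data and on the same interval, and
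\[
\sup_{0\le t\le T}\|f^\eps(t)-f(t)\|_{L^1(\T^d\times\R^d)}\le C\eps^2.
\]
\end{corollary}

\begin{corollary}
\label{c:pom}
Let $w_*(\theta)$, with $q$ constant, define a smooth equilibrium of \eqref{landau} that has positive principal curvatures and satisfies \eqref{pom}. Then the conclusions of Theorem~\ref{th:main} hold for $w_*$.
\end{corollary}

\subsection{Failure of well-posedness}

The curvature hypothesis in Corollary~\ref{c:pom} cannot be dropped.

\begin{theorem}
\label{th:ill}
Let $d=2$ and $F=g>0$. Let $w_*(\theta)$, with $q$ constant, define an equilibrium as in Proposition~\ref{p:non}. Then \eqref{pom} holds, but the conclusions of Theorem~\ref{th:main} are false for every $m\ge m_0$, even when restricted to $\eps=0$.
\end{theorem}

\pf Suppose that they hold. By Proposition~\ref{p:non}, the interior of $\mathcal U$ contains a steady solution $w_1(\theta)$ with a growing mode $\psi(\theta)e^{i(\xi\cdot x-|\xi|ct)}$. Here $\psi$ and $c$ are fixed, $\Im c>0$, and $\xi\in\mathbb Z^2$ may be taken arbitrarily large along a ray.

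Fix $\xi$, and let $w_1+\eta$ be the solution with $\eta(0)=\mu\Re(\psi e^{i\xi\cdot x})$, where $\mu\to0$. Uniformly on $[0,T]$, the function $\eta$ is $O(\mu)$ in $L^2$ by \eqref{lip}, and bounded in $H^{m-1}$ by \eqref{bound}. Since $m>3$, interpolation gives $\|\eta\|_{H^1}^2=o(\mu)$. Hence $\eta/\mu$ satisfies the linearized equation up to an error that tends to zero in $L^1$.

The Fourier coefficient of $\eta/\mu$ at $\xi$ therefore satisfies a linear ODE in $L^1(\Sp)$ with a bounded generator and a vanishing source. It converges to $\frac12\psi e^{-i|\xi|ct}$. Now \eqref{lip} implies $e^{|\xi|T\Im c}\le C|\xi|^2$, with $C$ independent of $\xi$, which is impossible for large $\xi$. $\Box$

\section{An averaging inequality}
\label{sec:av}

It remains to prove the estimates used at regular speeds in Proposition~\ref{p:loc}. They involve only the transport operator \eqref{defX}. As before, $(V,W)$ is within $\delta$ of $(V_0,0)$ in $C^k$, and $\chi$ is the multiplier associated with the set \eqref{cone} about $\omega_0=(e_0,c_0,\kappa_0)$. The passage from a resolvent bound to a smoothing bound is the device of Kato \cite{kato}.

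\begin{proposition}
\label{p:av}
Suppose that $c_0$ is a regular value of $V_0\cdot e_0$, and that $r$ is sufficiently small.

\smallskip\noindent
(a) Multiplication by $(V_0\cdot e-c-iy)^{-1}$, as an operator from $H^j(\Sp)$ to $H^{-j}(\Sp)$, extends to a norm-continuous function of $y\ge0$ and of $(e,c)$ within $2r$ of $(e_0,c_0)$.

\smallskip\noindent
(b) For sufficiently small $\delta$,
\begin{equation}
\|G\chi h\|+\|G^*\chi h\|+\|\chi G\chi h\|_\cY\le C\|h\|_{\cY'}.
\label{smooth}
\end{equation}
Moreover, $\|\chi(G-G^0)\chi\|_{\cY'\to\cY}\to0$ as $\delta\to0$, uniformly in $\eps$.
\end{proposition}

\pf Write $a=V_0\cdot e-c$. For small $r$ there is a partition of unity $\varrho_1+\varrho_2=1$ on $\Sp$ such that $|a|$ is bounded below on the support of $\varrho_1$, and $|\nabla_\theta a|$ on that of $\varrho_2$, for all the $(e,c)$ in question. Assertion (a) is clear for $\varrho_1/(a-iy)$. For $\phi,\phi'\in H^j(\Sp)$,
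\[
\int\frac{\varrho_2\phi\phi'}{a-iy}\,d\theta=i\int_0^\infty e^{-sy}\int e^{-isa}\varrho_2\phi\phi'\,d\theta\,ds.
\]
Two integrations by parts bound the inner integral by $C(1+s)^{-2}\|\phi\|_{H^j}\|\phi'\|_{H^j}$, and (a) follows by dominated convergence. The symbol of $G^0$ is $-i|\xi|^{-1}(a-i/|\xi|)^{-1}$, so
\begin{equation}
\|\chi G^0\chi\|_{\cY'\to\cY}\le C.
\label{frozen}
\end{equation}

For (b), we truncate the formula $G=\int_0^\infty e^{-s}e^{-sX}ds$. Let $\vartheta$ be smooth, equal to $1$ for $s\le-1$ and to $0$ for $s\ge0$. For $\ell\ge2$, set
\[
G_\ell=\int_0^\ell e^{-s}\vartheta(s-\ell)e^{-sX}\,ds.
\]
We claim that, when $\delta$ is small depending on $\ell$,
\begin{equation}
\|(G_\ell-G^0_\ell)\chi\|_{\cY'\to\cY}\le C_\ell\,\delta.
\label{trunc}
\end{equation}

Join the two sets of coefficients by $(V_0+\mu(V-V_0),\mu W)$, with $0\le\mu\le1$. The method of characteristics gives
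\[
e^{-sX}h(t,x,\theta)=J\,h(t-s,x-s\bar V,\Theta),
\]
where $\bar V$ is the mean of the velocity along the backward characteristic, $\Theta$ is its final angle, and $J^2$ is the Jacobian. For $0\le s\le\ell$, the functions $(\bar V,\Theta,J)$ of $(s,z,\theta)$ are within $C_\ell\delta$ of $(V_0,\theta,1)$ in $C^{k-2}$, and their $\mu$-derivatives are bounded by $C_\ell\delta$ in the same norm. We have $G_\ell\chi=\Op(\chi\sigma)$, where $\sigma(z,\zeta):H^j(\Sp)\to H^{-j}(\Sp)$ is given by
\[
\int(\sigma\phi)\phi'\,d\theta=\int_0^\ell\!\!\int e^{-is(\tau+\bar V\cdot\xi)}e^{-s}\vartheta(s-\ell)\,J\,\phi(\Theta)\phi'(\theta)\,d\theta\,ds.
\]
Differentiate once in $\mu$ and at most $n_0+1$ times in $(z,\zeta)$. With $\lambda=|\xi|$ and $\bar a=\bar V\cdot e-c$, the result is a finite sum of terms
\begin{equation}
\int_0^\ell\!\!\int e^{-i\lambda s\bar a}(\lambda s)^\nu\psi(s,\theta)\,d\theta\,ds,\qquad 0\le\nu\le n_0+2.
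\label{osc}
\end{equation}
Here $\psi$ vanishes to infinite order at $s=\ell$, and by the choice of $j$ its $C^{n_0+4}$-norm is at most $C_\ell\delta\|\phi\|_{H^j}\|\phi'\|_{H^j}$.

On the support of $\varrho_2$, the gradient $\nabla_\theta\bar a$ is bounded away from zero. Integrating by parts $\nu+2$ times in $\theta$ when $\lambda s\ge1$, we replace $(\lambda s)^\nu$ by $O((1+\lambda s)^{-2})$, whose integral is $O(1/\lambda)$. On the support of $\varrho_1$, the derivative $\partial_s(s\bar a)$ is bounded away from zero, and we integrate by parts $\nu+1$ times in $s$. The boundary terms vanish at the first $\nu$ steps. The last boundary term and the remaining integral are $O(1/\lambda)$. Thus \eqref{osc} is bounded by $C_\ell\lambda^{-1}\|\psi\|_{C^{n_0+4}}$.

Integrating in $\mu$, we see that $\chi(\sigma-\sigma^0)$ and its derivatives up to order $n_0+1$ are bounded by $C_\ell\delta(1+|\zeta|)^{-1}$. By the $L^2$-bound of Section~\ref{sec:not}, the corresponding operator has norm at most $C_\ell\delta$ from $H^{-1}_z$ to $L^2_z$ and from $L^2_z$ to $H^1_z$. Interpolation proves \eqref{trunc}.

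Finally, we remove the truncation. Since $X$ is skew-adjoint,
\begin{equation}
G^*G=GG^*=\tfrac12(G+G^*)=(1-X^2)^{-1}.
\label{GG}
\end{equation}
The function $\varpi(s)=e^{-s}(1-\vartheta(s-\ell))$ vanishes near $s=0$. Two integrations by parts give
\[
G-G_\ell=G^*\left(\int_0^\infty(\varpi-\varpi'')e^{-sX}ds\right)G,
\]
and, because $e^{-sX}$ is unitary,
\begin{equation}
|\langle(G-G_\ell)h,h'\rangle|\le Ce^{-\ell}\|Gh\|\,\|Gh'\|.
\label{tail}
\end{equation}
The same relations hold for $G^0$.

Let $h$ be a smooth, rapidly decreasing function with $\|h\|_{\cY'}=1$. From \eqref{frozen} and \eqref{GG} we have $\|G^0\chi h\|\le C$. Then \eqref{tail} gives $|\langle G_\ell^0\chi h,\chi h\rangle|\le C$, independently of $\ell$. Using \eqref{trunc}--\eqref{tail}, we get
\[
\|G^*\chi h\|^2=\|G\chi h\|^2=\Re\langle G\chi h,\chi h\rangle\le C+C_\ell\delta+Ce^{-\ell}\|G\chi h\|^2.
\]
For one large $\ell$ and all small $\delta$, this bounds the first two terms in \eqref{smooth}. It now follows from \eqref{trunc} and \eqref{tail} that, for every $\ell$ and correspondingly small $\delta$,
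\[
\|\chi(G-G^0)\chi\|_{\cY'\to\cY}\le Ce^{-\ell}+C_\ell\delta.
\]
Letting $\delta\to0$ and then $\ell\to\infty$ proves the last assertion. Together with \eqref{frozen}, it also bounds the third term in \eqref{smooth}. $\Box$

\end{document}
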